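\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\mathbf g}
\newcommand{\bL}{\mathbf L}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\ul}{\underline}
\newcommand{\dbar}{\bar\partial}
\newcommand{\hq}{/\!\!/\!\!/}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
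\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\title[Hitchin metrics with small weights]{Hitchin metrics with small parabolic weights\\ in arbitrary rank and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Hitchin metric near the trivial solution of the self-duality equations, for every rank, genus and flag type, and for all small parabolic weights and complex masses. There is one real analytic hyper-K\"ahler metric on a ball in the representation space of a comet-shaped quiver, independent of the weights and masses, whose hyper-K\"ahler quotients are isometric to open subsets of all these moduli spaces. It follows that the rescaled Hitchin metrics converge real analytically to Nakajima's metric as the weights and masses tend to zero. We give the first correction in closed form in terms of Green's function. On the sphere, the $k$-th Taylor coefficient is expressed by single-valued multiple polylogarithms of weight exactly $k$.
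\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $g$ with marked points $p_1,\dots,p_n$. A unitary connection $\nabla$ and a Higgs field $\Psi$ on a hermitian bundle of rank $r$ over the punctured surface solve Hitchin's self-duality equations \cite{Hi} exactly when
\begin{equation}\label{eq:family}
\nabla^\lambda=\nabla+\lambda^{-1}\Psi+\lambda\Psi^\dagger
\end{equation}
is flat for all $\lambda\in\C^*$. At each puncture one prescribes a flag type, parabolic weights $\alpha$, and the eigenvalues $m$ of the residue of $\Psi$, called complex masses. The resulting moduli space $\cM(\tau)$, $\tau=(\alpha,m)$, carries a hyper-K\"ahler $L^2$-metric $\bg_\cM$ \cite{Si,Ko,BB}. This metric is defined through a nonlinear elliptic equation and is hard to compute.

Heller, Heller and Traizet \cite{HHT} showed that it becomes accessible for small weights. They treat strongly parabolic ($m=0$) bundles of rank two on the 4-punctured sphere with all weights equal to $\pm t$. They prove that $\bg_\cM/t$ is real analytic in $t$, that its limit is the Eguchi--Hanson metric modulo $\Z_2\times\Z_2$, and that the Taylor coefficients of order $k$ involve multiple polylogarithms of weight at most $k+1$. Heller, Heller and Meneses \cite{HHM} extended this to the $n$-punctured sphere with generic weights $t\alpha$, where the limit is a hyperpolygon space. Fredrickson and Yae \cite{FY} independently proved pointwise convergence by PDE methods. All three papers assume $r=2$, $g=0$ and $m=0$.

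Higher rank and higher genus are proposed as generalizations in \cite{HHM}. The expected limits are the Nakajima varieties $\cX(\tau)$ of the comet-shaped quivers of Rayan and Schaposnik \cite{RS}. For $g=0$, Yae \cite{Yae} identified the holomorphic symplectic structures in every rank, extending the correspondence of \cite{GM}, and left the metrics to future work.

In this paper we treat all $r$, $g$, $n$, flag types and masses. We obtain the limit from an exact finite-dimensional model. Let $V$ be the quaternionic representation space of the comet-shaped quiver and $K$ its unitary gauge group, so that $\cX(\tau)=V\hq_\tau K$. A point is \emph{regular} if its stabilizer consists of scalars. The \emph{admissible} parameters $\tau$ are those with strictly ordered weights that satisfy the degree and residue conditions. See Section \ref{sec:pre} for details.

\begin{theorem}\label{thm:model}
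Fix $\Sigma$, the punctures, the rank and the flag types. There are $\varepsilon>0$ and a $K$-invariant real analytic hyper-K\"ahler metric on $\cB=\{v\in V:|v|<\varepsilon\}$ with the following properties.
\begin{enumerate}
\item Its complex structure $I$, holomorphic symplectic form and complex moment map are those of $V$. It has a K\"ahler potential $\kappa=|v|^2+O(|v|^4)$.
\item For every admissible $\tau$ with $|\tau|<\varepsilon$ there is an injective map
\[
\cB\hq_\tau K\longrightarrow\cM(\tau).
\]
A point is regular if and only if its image is stable. On the regular locus the map is a hyper-K\"ahler isometry onto an open subset.
\end{enumerate}
\end{theorem}

Neither the ball nor its metric depends on $\tau$, and $\tau$ need not be generic. The case $n=0$ is included. Rescaling the ball gives the limit.

\begin{theorem}\label{thm:limit}
Let $\tau$ be admissible and let $\mathcal U$ be a relatively compact open subset of the regular locus of $\cX(\tau)$. For small $t>0$ there are holomorphic open embeddings $\iota_t\colon\mathcal U\to\cM(t\tau)$ such that $t^{-1}\iota_t^*\bg_\cM$ extends real analytically in $\sqrt t$ to $t=0$, and
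\[
t^{-1}\iota_t^*\bg_\cM=\bg_\cX+O(t)\qquad\text{in }C^\infty,
\]
where $\bg_\cX$ is Nakajima's metric. If $g=0$, the family is real analytic in $t$, and $\iota_t$ is the map of \cite{GM,Yae} given by Fuchsian Higgs fields.
\end{theorem}

If $\cX(\tau)$ is non-empty and all its points are regular, it is complete. Then $(\cM(t\tau),\bg_\cM/t)$ converges to it in the pointed smooth topology. For the affine quivers of type $E_6,E_7,E_8$ and generic $\tau$, the space $\cX(\tau)$ is ALE \cite{Kr1} and $\cM(t\tau)$ is ALG \cite{Cao}. For these types Theorem \ref{thm:limit} gives the degeneration from ALG to ALE conjectured by Cherkis, see the introduction of \cite{Yae}.

The Taylor coefficients can be computed.

\begin{theorem}\label{thm:taylor}
\begin{enumerate}
\item In every genus the quartic part $\kappa_4$ of $\kappa$ is the explicit Green energy \eqref{eq:kappa4}, and the K\"ahler forms satisfy
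\[
t^{-1}\iota_t^*\omega_\cM=\omega_\cX+\tfrac{it}{2}\,\partial\dbar\big(\kappa_4|_\cX\big)+O(t^{3/2}).
\]
For $g=0$ and $p_i\in\C$, with the residues $\lambda^{-1}R_i+S_i-\lambda R_i^\dagger$ of the twistor lines of $V$,
\begin{equation}\label{eq:sphere}
\kappa_4=\sum_{i<j}\log|p_i-p_j|^2\,\tr\big(S_iS_j-R_iR_j^\dagger-R_i^\dagger R_j\big).
\end{equation}
\item Let $g=0$, and let $\mathcal H_k$ be the $\Q(i)$-span of the products of total weight $k$ of single-valued multiple polylogarithms of the punctures and their conjugates (Section \ref{sec:higher}). Then $\kappa$ is even, and its part of degree $2k+2$ has coefficients in $\mathcal H_k$. The coefficient of $t^k$ in $t^{-1}\iota_t^*\bg_\cM$ is a finite $\mathcal H_k$-linear combination of tensors that do not depend on the position of the punctures.
\end{enumerate}
\end{theorem}

As in \cite{HHT,HHM}, we solve a monodromy problem by the implicit function theorem in a Wiener algebra, and we recover the solutions by loop group factorization \cite{DPW}. Two things are done differently. First, we solve the monodromy problem \emph{before} imposing the moment map equations, at the cost of an auxiliary puncture. The problem is then non-degenerate at $0\in V$, which is why one ball serves all $\tau$. Second, we carry out the factorization up to the punctures by comparison with Nahm's equations, so we need no continuity argument to recognize twistor lines.

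Several ingredients are known. Our potential is a matrix version of the flat connection of D'Hoker, Hidding and Schlotterer \cite{DHS}. The gauge transformation to its conjugate is modelled on Brown's single-valued hyperlogarithms \cite{Br}; see \cite{BBM} for higher genus. That monodromy respects the symplectic structures goes back to \cite{AM}. Nahm's equations on a half-line \cite{Kr2} appear as a local model for Hitchin spaces in \cite[Section 3.8]{GW}, and the gradient flow that we use to solve them is due to Bielawski \cite{Bi} for a single edge.

Our results concern a neighbourhood of the trivial solution. We do not estimate $\varepsilon$, and we do not treat other structure groups, higher order poles, or non-scalar graded residues.

Section \ref{sec:pre} fixes conventions. Section \ref{sec:potential} introduces the potential and the real structure. In Section \ref{sec:sections} we construct real sections and the metric on $\cB$, and in Section \ref{sec:twistor} we identify its quotients with Hitchin spaces. The first order approximation and the limit are derived in Section \ref{sec:limit}, and the higher order terms in Section \ref{sec:higher}.

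\section{Preliminaries}\label{sec:pre}

We write $\dagger$ for the conjugate transpose. Gauge transformations act on connection forms by $\eta.Y=Y^{-1}\eta Y+Y^{-1}dY$, so that $-(\eta.Y)^\dagger=(-\eta^\dagger).(Y^\dagger)^{-1}$. We encode a hyper-K\"ahler structure by its twisted symplectic form
\[
\varpi=\lambda^{-1}\Omega+2\omega-\lambda\bar\Omega,\qquad \omega=\omega_I,\quad\Omega=\omega_J+i\omega_K .
\]

\subsection{Loop groups}
Let $\cW$ be the Banach algebra of series $f=\sum_k[f]_k\lambda^k$ on $|\lambda|=1$ with $\sum|[f]_k|<\infty$. Let $\cW^{\ge l}$ be the subspace where $[f]_k=0$ for $k<l$. We use the same symbols for matrix-valued loops, and put
\[
f^*(\lambda)=f(-1/\bar\lambda)^\dagger .
\]
Convergent power series can be evaluated on small elements of $\cW$. Let $\Lambda_+$ be the group of units of the matrix algebra $\cW^{\ge0}$.

By the inverse function theorem, every $H=H^*$ close to $1$ has a unique Birkhoff factorization $H=B^*B$ with $B\in\Lambda_+$ close to $1$ and $[B]_0$ hermitian. The factor $B$ depends analytically on $H$. In general, the existence of a factorization $H=B^*B$ is an open condition, and by Liouville's theorem $B$ is unique up to a $\lambda$-independent unitary left factor.

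\subsection{Parabolic Higgs bundles}
A flag type at $p_i$ is a sequence $r=r_{i,0}>r_{i,1}>\dots>r_{i,\ell_i}>r_{i,\ell_i+1}=0$. Given real weights $\alpha_{i,k}$ and complex masses $m_{i,k}$ for $0\le k\le\ell_i$, put
\[
\tau_{i,k}=\lambda^{-1}m_{i,k}+\alpha_{i,k}-\lambda\bar m_{i,k}.
\]
We call $\tau$ \emph{admissible} if $\alpha_{i,0}<\dots<\alpha_{i,\ell_i}$ for all $i$ and $\sum_{i,k}(r_{i,k}-r_{i,k+1})\tau_{i,k}=0$.

For $|\alpha_{i,k}|<\frac12$, let $\cM(\tau)$ be the moduli space of polystable parabolic Higgs bundles of rank $r$ and degree $0$ of the following type. The fibre at $p_i$ has a flag $F_{i,0}\supset\dots\supset F_{i,\ell_i}$ with $\dim F_{i,k}=r_{i,k}$. The Higgs field has simple poles and its residues preserve the flags. The quotient $F_{i,k}/F_{i,k+1}$ has weight $\alpha_{i,k}$, and the residue acts on it as the scalar $m_{i,k}$. For $g=0$ and trace-free $\tau$ this is the $\mathrm{SL}(r,\C)$ moduli space.

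Near a puncture we use a centered coordinate $z=e^{-s+i\theta}$. A hermitian metric is \emph{adapted} if it is mutually bounded with $\bigoplus_k|z|^{2\alpha_{i,k}}$ for a splitting of the flag. We write \eqref{eq:family} as $d+\cA$ in a unitary frame, so that $\cA^*=-\cA$. We use two known results.

\smallskip\noindent\textbf{(S)} \cite{Si} A parabolic Higgs bundle with an adapted harmonic metric is polystable. Two such bundles are isomorphic if and only if the corresponding solutions are unitarily gauge equivalent. The bundle is stable if and only if all unitary automorphisms of the solution are scalar.

\smallskip\noindent\textbf{(H)} \cite{Ko,BB} The stable locus of $\cM(\tau)$ is a hyper-K\"ahler manifold of complex dimension
\begin{equation}\label{eq:dim}
2(g-1)r^2+2+2\sum_{i}\sum_{k\ge1}r_{i,k}(r_{i,k-1}-r_{i,k}).
\end{equation}
It is the hyper-K\"ahler quotient, for the $L^2$-metric, of the space of pairs $(\nabla,\Psi)$ for which $\cA$ differs near each $p_i$ from the block diagonal model
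\begin{equation}\label{eq:modelsol}
\bigoplus_k\Big(\lambda^{-1}m_{i,k}\frac{dz}{z}+i\alpha_{i,k}\,d\theta+\lambda\bar m_{i,k}\frac{d\bar z}{\bar z}\Big)
\end{equation}
by terms that decay exponentially in $s$.
\smallskip

For a smooth family of connection forms $\eta$ on a surface $S$, define a 2-form on the parameter space by
\[
\cO_S(\eta)=-\frac1{2\pi}\int_S\tr(\delta_1\eta\wedge\delta_2\eta).
\]
Here $\delta_1,\delta_2$ are derivatives along two commuting vector fields on the parameter space, and $\delta$ will denote the exterior derivative there. We normalize the $L^2$-norm of a variation $(\dot A^{0,1},\dot\Psi)$ to be $\frac{i}{2\pi}\int\tr\big((\dot A^{0,1})^\dagger\wedge\dot A^{0,1}+\dot\Psi\wedge\dot\Psi^\dagger\big)$. Then the flat twisted symplectic form is $\cO_\Sigma$. Thus (H) says that $\varpi_\cM$ pulls back to $\cO_\Sigma(\cA)$ under any smooth family of stable solutions with these asymptotics.

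\subsection{Comet-shaped quivers}
The quiver has a central vertex carrying $\C^r$, with $g$ loops and $n$ legs attached to it. The $i$-th leg carries $\C^{r_{i,1}},\dots,\C^{r_{i,\ell_i}}$. A point $v=(x,y)\in V$ consists of maps
\[
x_{i,k}\colon\C^{r_{i,k}}\to\C^{r_{i,k-1}},\qquad y_{i,k}\colon\C^{r_{i,k-1}}\to\C^{r_{i,k}},\qquad x^j,y^j\in\mathfrak{gl}(r,\C),
\]
for $1\le k\le\ell_i$ and $1\le j\le g$. Maps with other indices are zero. The group $K=\U(r)\times\prod_{i,k\ge1}\U(r_{i,k})$ preserves $\Omega=i\tr(\delta x\wedge\delta y)$, where we sum over all edges. The complex moment map $\mu$ has the components
\[
\mu_0=\sum_ix_{i,1}y_{i,1}+\sum_j[x^j,y^j],\qquad \mu_{i,k}=x_{i,k+1}y_{i,k+1}-y_{i,k}x_{i,k}.
\]
Let $L(x,y)=(y^\dagger,x^\dagger)$. The \emph{flat line} of $v$ is the loop
\[
\ul\bv=(\ul\bx,\ul\by)=(x-\lambda y^\dagger,\ \lambda^{-1}y+x^\dagger).
\]
Flat lines are exactly the loops with $\bx\in\cW^{\ge0}$, $\by\in\cW^{\ge-1}$ and $\by=\bx^*$. The pull-back of $\Omega$ by $v\mapsto\ul\bv(\lambda)$ is the twisted symplectic form of the flat metric, and $\mu(\ul\bv)$ is its hyper-K\"ahler moment map. Define $\zeta_\tau$ by
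\[
\zeta_0=-\sum_i\tau_{i,0},\qquad\zeta_{i,k}=\tau_{i,k-1}-\tau_{i,k}.
\]
The Nakajima variety \cite{Na} is $\cX(\tau)=\{v:\mu(\ul\bv)=\zeta_\tau\}/K$. Its regular locus has complex dimension $\dim_\C V-2(\dim K-1)$, which equals \eqref{eq:dim}.

\subsection{The symplectic form and gauge transformations}
Consider families of flat connections $\eta$ and of gauge transformations $Y$, and put $\xi_a=\delta_aY\,Y^{-1}$. For a circle $C=\{|z|=\mathrm{const}\}$, oriented counterclockwise, let
\[
\partial_C(\eta,Y)=\frac1{2\pi}\oint_C\tr\big(\xi_1\,\delta_2\eta-\xi_2\,\delta_1\eta+\xi_1\,d^\eta\xi_2\big).
\]

\begin{lemma}\label{lem:boundary}
Let $S$ be the complement in $\Sigma$ of finitely many disjoint discs with boundary circles $C$.
\begin{enumerate}
\item $\cO_S(\eta.Y)=\cO_S(\eta)+\sum_C\partial_C(\eta,Y)$.
\item $\partial_C(\eta,YY')=\partial_C(\eta,Y)+\partial_C(\eta.Y,Y')$.
\item Suppose $\eta|_C=iA\,d\theta$, with $A$ and $Y$ constant along $C$. If $Y=e^{cA}$ for a fixed number $c$, then $\partial_C(\eta,Y)=0$. If $A=xy$ up to a fixed scalar, then
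\[
\partial_C(\eta,Y)=\Omega(x,y)-\Omega(Y^{-1}x,yY),
\]
where $\Omega(x,y)=i\tr(\delta x\wedge\delta y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\delta_a(\eta.Y)=Y^{-1}(\delta_a\eta+d^\eta\xi_a)Y$ and $d^\eta\delta_a\eta=0$. Hence (1) is Stokes' theorem. The two sides of (2) differ by the integral over $C$ of the exact form $\frac1{2\pi}d\tr(\xi_1Y\xi_2'Y^{-1})$. In (3), the Maurer--Cartan equation gives $\partial_C(\eta,Y)=-i\,\delta\tr(A\,\delta Y\,Y^{-1})$. For $Y=e^{cA}$ the 1-form $\tr(A\,\delta Y\,Y^{-1})=c\tr(A\,\delta A)$ is closed. The last claim follows from $\Omega(x,y)=-i\,\delta\tr(y\,\delta x)$, from
\[
\tr\big(yY\,\delta(Y^{-1}x)\big)=\tr(y\,\delta x)-\tr(xy\,\delta Y\,Y^{-1}),
\]
and from the closedness of $\tr(\delta Y\,Y^{-1})$.
\end{proof}

The same calculation shows that a family of base changes at a vertex does not change the pull-back of $\Omega$, provided that $\mu$ is a fixed scalar at that vertex.

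\section{The potential and the real structure}\label{sec:potential}

\subsection{The potential}
Choose an auxiliary point $p_0$ and put $\Sigma^0=\Sigma\setminus\{p_0,\dots,p_n\}$. Fix centered coordinates $z_i$ and disjoint discs $D_i=\{|z_i|\le\varrho\}$ with $\varrho\le1$. We often write $z$ for $z_i$. Let $\nu_1,\dots,\nu_g$ be holomorphic 1-forms with $\frac{i}{2\pi}\int\nu_j\wedge\bar\nu_k=\delta_{jk}$. For a tuple $w=(A_1,\dots,A_n,x^j,y^j)$ of $r\times r$ matrices put
\[
a=-\sum_jx^j\bar\nu_j,\qquad\varphi=\sum_jy^j\nu_j,\qquad A_0=-\sum_{i\ge1}A_i-\sum_j[x^j,y^j].
\]
For a finite measure $\rho$, let $\mathcal S\rho$ be the unique $(1,0)$-form that is orthogonal to all $\nu_j$ and satisfies $\dbar\mathcal S\rho=\rho-(\int\rho)\delta_{p_0}$. The kernel of $\mathcal S$ has simple poles, so $\mathcal S$ is bounded from measures to $L^{3/2}$. We have $\mathcal S(2\pi i\delta_{p_i})=\partial u_i$, where $u_i$ is real and harmonic with logarithmic singularities at $p_i$ and $p_0$.

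\begin{lemma}\label{lem:potential}
For small $w$ there is a flat connection form $\eta(w)=a+\psi$ on $\Sigma^0$, holomorphic in $w$ and equivariant under conjugation, with the following properties.
\begin{enumerate}
\item $\psi$ has type $(1,0)$ and is linear in $(A_1,\dots,A_n,y^j)$, and $\psi-\varphi$ is orthogonal to all $\nu_j$.
\item For $0\le i\le n$ there is a smooth gauge transformation $G_i$ on $D_i$, holomorphic in $w$, with $G_i(p_i)=1$, $G_i|_{w=0}=1$ and $\eta.G_i=A_i\,dz/z$.
\item $\cO_\Sigma(\eta)=\sum_j\Omega(x^j,y^j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $a$ we solve
\[
\psi=\varphi+\mathcal S\Big(2\pi i\sum_{i\ge1}A_i\delta_{p_i}-[a\wedge\psi]\Big)
\]
by a Neumann series in $L^{3/2}$. This gives (1). Since $\int[a\wedge\psi]=\int[a\wedge\varphi]=-2\pi i\sum[x^j,y^j]$, we obtain
\[
\dbar\psi+[a\wedge\psi]=2\pi i\sum_{i\ge0}A_i\delta_{p_i}.
\]
As $da=0$ and $a\wedge a=0$, the connection $d+\eta$ is flat on $\Sigma^0$.

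The connection $d+a$ is flat as well. On a neighbourhood of $D_i$ choose $u$ with $a.u=0$ and $u(p_i)=1$. Then $\eta.u=u^{-1}\psi u$ is meromorphic with a simple pole of residue $A_i$. This residue is small, hence non-resonant, and Frobenius' normal form gives (2). Finally $\tr(\delta_1\eta\wedge\delta_2\eta)=\tr(\delta_1\psi\wedge\delta_2a+\delta_1a\wedge\delta_2\psi)$, and in the integral we may replace $\psi$ by $\varphi$. This gives (3).
\end{proof}

For $g=0$ and $p_0=\infty$, the potential is the Fuchsian system $\eta=\sum A_i\frac{dz}{z-p_i}$.

\subsection{The real structure}
In this subsection a prime marks quantities evaluated at $w'$.

\begin{proposition}\label{pro:H}
For small $w$ there are a unique small $w'$ and a unique $H\colon\Sigma^0\to\GL(r,\C)$ such that $\eta=(-\eta'^\dagger).H$, that is,
\begin{equation}\label{eq:dH}
dH=H\eta+\eta'^\dagger H,
\end{equation}
and such that, for constant matrices $c_i$ with $c_0=1$,
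\begin{equation}\label{eq:Hloc}
H=(G_i'^\dagger)^{-1}\,c_i\,|z|^{2A_i}\,G_i^{-1}\quad\text{on }D_i\setminus\{p_i\}.
\end{equation}
The quantities $\overline{w'}$, $H$ and $c_i$ are holomorphic in $w$ and $\U(r)$-equivariant. Moreover
\[
A_i'^\dagger=c_iA_ic_i^{-1},\qquad w''=w,\qquad H'=H^\dagger,\qquad c_i'=c_i^\dagger,
\]
and $w'=(A_i^\dagger,(y^j)^\dagger,(x^j)^\dagger)+O(|w|^2)$.
\end{proposition}

\begin{proof}
Fix a base point in $D_0\setminus\{p_0\}$ and a branch of $\log z$ there. Let $\Phi$ be the parallel frame of $d+\eta$ that equals $G_0z^{-A_0}$ near the base point, and let $M(w)$ be its monodromy representation. The group $\pi_1(\Sigma^0)$ is free of rank $2g+n$, and the forms $\partial u_i,\nu_j,\bar\nu_j$ are a basis of $H^1(\Sigma^0,\C)$. The differential of $M$ at $0$ is minus the period map, so $M$ is a biholomorphism near $0$. Define $w'$ by $M(w')^\dagger=M(w)^{-1}$ and put $H=(\Phi'^\dagger)^{-1}\Phi^{-1}$. Then $H$ is single-valued and solves \eqref{eq:dH}.

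By \eqref{eq:dH}, on $D_i$ we have $G_i'^\dagger HG_i=\bar z^{A_i'^\dagger}c_iz^{A_i}$ for a constant $c_i$, and $c_0=1$ by construction. Single-valuedness means $e^{2\pi iA_i'^\dagger}c_i=c_ie^{2\pi iA_i}$. Since the residues are small, this gives $A_i'^\dagger c_i=c_iA_i$, and \eqref{eq:Hloc} follows. Conversely, \eqref{eq:dH} and \eqref{eq:Hloc} for $i=0$ force our definitions of $w'$ and $H$. The symmetries follow from this uniqueness. To first order, $\eta$ and $-\eta'^\dagger$ have the same periods. As $\partial u_i$ is cohomologous to $-\dbar u_i$, this is the last assertion.
\end{proof}

A point $v\in V$ determines $w=w(v)$ by $A_i=x_{i,1}y_{i,1}$, and then $A_0=-\mu_0(v)$. For small $v$ we define $v'=\sigma(v)$ as follows. The loop components of $v'$ are those of $w'$. On the first edge of each leg we put
\begin{equation}\label{eq:sigma}
x_{i,1}'^\dagger=y_{i,1}c_i^{-1},\qquad y_{i,1}'^\dagger=c_ix_{i,1}.
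\end{equation}
On all other edges $v'$ agrees with $Lv$. Note that $w(v')=w'$.

\begin{lemma}\label{lem:sigma}
The map $\sigma=L+O(|v|^2)$ is an anti-holomorphic $K$-equivariant involution near $0\in V$. It satisfies $\mu\circ\sigma=\mu^\dagger$ and $\sigma^*\Omega=\bar\Omega$.
\end{lemma}

\begin{proof}
Everything except the last identity follows from Proposition \ref{pro:H}; for $\mu_0$ we use $c_0=1$. For the last identity, apply Lemma \ref{lem:boundary} to $\eta=(-\eta'^\dagger).H$ and the four factors in \eqref{eq:Hloc}, and let the circles shrink. The outer factors are $1+O(|z|)$ together with their variations, so their contributions tend to $0$. The factor $|z|^{2A_i}$ contributes $0$. The factor $c_i$ acts on a connection that restricts to $iA_i'^\dagger d\theta$, where $A_i'^\dagger=y_{i,1}'^\dagger x_{i,1}'^\dagger$. For $i\ge1$ it therefore contributes
\[
\Omega(y_{i,1}'^\dagger,x_{i,1}'^\dagger)-\Omega(x_{i,1},y_{i,1})=\overline{\Omega(x_{i,1}',y_{i,1}')}-\Omega(x_{i,1},y_{i,1}),
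\]
and for $i=0$ it contributes nothing. Since $\cO_\Sigma(-\eta'^\dagger)=\overline{\cO_\Sigma(\eta')}$, Lemma \ref{lem:potential}(3) gives the identity for the sum over the loops and first edges. On the other edges it holds because $L^*\Omega=\bar\Omega$.
\end{proof}

\section{Constructing real holomorphic sections}\label{sec:sections}

\subsection{Solving the monodromy problem}
Let $\mathbf V^+$ be the space of loops $\bv=(\bx,\by)$ in $V$ with $\bx\in\cW^{\ge0}$ and $\by\in\cW^{\ge-1}$. On $|\lambda|=1$ the antipodal map is $\lambda\mapsto-\lambda$. We call a small loop \emph{real} if
\begin{equation}\label{eq:real}
\sigma(\bv(\lambda))=\bv(-\lambda)\qquad\text{for }|\lambda|=1.
\end{equation}

\begin{proposition}\label{pro:IFT}
For every small $v=(x,y)\in V$ there is a unique small real $\bv\in\mathbf V^+$ with $[\bx]_0=x$ and $[\by]_{-1}=y$. It depends real analytically and $K$-equivariantly on $v$, and $\bv=\ul\bv+O(|v|^2)$.
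\end{proposition}

\begin{proof}
The map $(\bs\bv)(\lambda)=\sigma(\bv(-\lambda))$ is a real analytic involution near $0\in\cW\otimes V$, with differential $\bL(\bx,\by)=(\by^*,\bx^*)$ at $0$. Put
\[
E(\bv)=(1-\bL)(\bv-\bs\bv).
\]
If $e=\bv-\bs\bv$, then $-e=\bs\bv-\bs(\bs\bv)=\bL e+o(\|e\|)$ as $\bv\to0$. Hence $E(\bv)=2e+o(\|e\|)$, and a small $\bv$ is real if and only if $E(\bv)=0$.

The map $E$ takes values in the $(-1)$-eigenspace of $\bL$. An element of this space is determined by its first component, which is an arbitrary loop. Up to a factor $2$ in the first entry, the differential of $\bv\mapsto(E(\bv),[\bx]_0,[\by]_{-1})$ at $0\in\mathbf V^+$ is therefore
\begin{equation}\label{eq:linear}
(\bx,\by)\longmapsto(\bx-\by^*,[\bx]_0,[\by]_{-1}).
\end{equation}
The loop $\by^*$ has degree at most $1$, with $[\by^*]_1=-[\by]_{-1}^\dagger$. Given $[\bx]_0$ and $[\by]_{-1}$, the positive coefficients of $\bx-\by^*$ thus determine the rest of $\bx$, and the other coefficients determine the rest of $\by$. So \eqref{eq:linear} is an isomorphism, and the inverse function theorem applies.
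\end{proof}

\subsection{The hyper-K\"ahler metric on the ball}
Let $\varpi(\lambda)$ be the pull-back of $\Omega$ by $v\mapsto\bv(\lambda)$. Its coefficients lie in $\cW^{\ge-1}$. By \eqref{eq:real} and Lemma \ref{lem:sigma} we have $\overline{\varpi(-\lambda)}=\varpi(\lambda)$ on the unit circle. The same reasoning applies to $\mu(\bv)$. Hence both are Laurent polynomials:
\begin{equation}\label{eq:varpi}
\varpi=\lambda^{-1}\Omega+2\omega-\lambda\bar\Omega,\qquad\mu(\bv)=\lambda^{-1}\mu(v)+\mu_{\mathbb R}(v)-\lambda\mu(v)^\dagger .
\end{equation}
Here $\omega$ is a real closed 2-form and $\mu_{\mathbb R}$ is hermitian.

\begin{proposition}\label{pro:HK}
On a small ball $\cB$, the form $\varpi$ defines a $K$-invariant real analytic hyper-K\"ahler structure. Its complex structure $I$ is that of $V$, it agrees with the flat structure at $0$, and its moment map is $\mu(\bv)$.
\end{proposition}

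\begin{proof}
As a pull-back of $\Omega$, the form $\varpi(\lambda)$ has rank at most $\dim_\C V$ on the complexified tangent space. This holds for $|\lambda|=1$, hence for all $\lambda\in\C^*$. Write $\varpi$ as a block matrix with respect to types. For small $\lambda$ the block $\lambda^{-1}\Omega+2\omega^{2,0}$ is invertible, so its Schur complement vanishes:
\[
2\omega^{0,2}-\lambda\bar\Omega+4(\omega^{1,1})^T(\lambda^{-1}\Omega+2\omega^{2,0})^{-1}\omega^{1,1}=0 .
\]
Letting $\lambda\to0$ shows that the real form $\omega$ has type $(1,1)$, and then $\bar\Omega=4(\omega^{1,1})^T\Omega^{-1}\omega^{1,1}$. At $0$ the form $\omega$ is the flat K\"ahler form, so it is positive nearby. In a unitary frame the last identity reads $J^2=-1$, where $J$ is the endomorphism defined by $\operatorname{Re}\Omega$. Thus $\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ are the fundamental forms of an almost hyper-hermitian structure. They are closed, so the structure is hyper-K\"ahler by \cite[Lemma 6.8]{Hi}. The moment map identity pulls back under the equivariant maps $v\mapsto\bv(\lambda)$.
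\end{proof}

We let $\kappa$ be the real analytic function with $2\omega=i\partial\dbar\kappa$ whose Taylor series has no pluriharmonic terms. We put $\cB\hq_\tau K=\{v\in\cB:\mu(\bv)=\zeta_\tau\}/K$.

\section{Twistor lines}\label{sec:twistor}

To a point $v\in\cB$ with $\mu(\bv)=\zeta_\tau$ we attach the parabolic Higgs bundle
\begin{equation}\label{eq:higgs}
\Big(\dbar+a,\quad\psi(w(v))+\sum_im_{i,0}\,\partial u_i,\quad F_{i,k}=\im(x_{i,1}\cdots x_{i,k})\Big).
\end{equation}
We will show that the real section $\bv$ produces its harmonic metric.

Consider the rank one harmonic bundle with Higgs field $\sum m_{i,0}\partial u_i$ and metric $\exp(\sum\alpha_{i,0}u_i)$. Tensoring with it or its dual affects neither stability nor the $L^2$-metric. In this section we may therefore assume $\tau_{i,0}=0$ for $i\ge1$, provided that we treat $p_0$ as a further puncture, with trivial flag and with $\tau_{0,0}=-\zeta_0$. We keep the original value of $\zeta_\tau$.

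\subsection{The model at a puncture}
We consider a single leg and drop the index $i$. Let $K'=\prod_{k\ge1}\U(r_k)$. Let $Z$ be the set of $v=(x_k,y_k)$ whose flat line solves the moment map equations at the vertices $k\ge1$. For $0\le k\le\ell$ put
\[
T_k=\ul\bx_{k+1}\ul\by_{k+1}+\tau_k=\lambda^{-1}R_k+S_k-\lambda R_k^\dagger .
\]
The equations say that $T_k=\ul\by_k\ul\bx_k+\tau_{k-1}$ for $k\ge1$. Consequently
\begin{equation}\label{eq:intertwine}
T_{k-1}\ul\bx_k=\ul\bx_kT_k,\qquad\ul\by_kT_{k-1}=T_k\ul\by_k .
\end{equation}

Since the weights increase, the standard description of this quotient applies, see \cite{Ki}, \cite[Section 7]{Na} and \cite[Section 2]{Yae}. The maps $x_k$ are injective, $Z$ is smooth, and $K'$ acts freely on it. With $F_k=\im(x_1\cdots x_k)$, the map $v\mapsto(F,R_0)$ identifies $Z/K'$ with the space of pairs consisting of a flag and an endomorphism that preserves it and acts as $m_k$ on $F_k/F_{k+1}$.

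Let $v^\infty\in Z$ be a point at which all maps are diagonal with respect to the standard flag, so that $T_0=\bigoplus_k\tau_k$. It is obtained by solving $yx=m_j-m_{k-1}$ and $|x|^2-|y|^2=\alpha_j-\alpha_{k-1}$ for scalars $x,y$ on the $j$-th block of the $k$-th edge, $j\ge k$.

\begin{lemma}\label{lem:leg}
For $v\in Z$ there are smooth paths $b_k\colon[0,\infty)\to\Lambda_+$ with $b_k(0)=1$ and $e^{-2sT_k}=b_k^*b_k$, which have the following properties.
\begin{enumerate}
\item The loops $(b_{k-1}\ul\bx_kb_k^{-1},\,b_k\ul\by_kb_{k-1}^{-1})$ form the flat line of a point $v(s)\in Z$. We have $|v(s)|\le|v|$ and
\begin{equation}\label{eq:bdot}
\dot b_k=-\big(S_k(s)-2\lambda R_k(s)^\dagger\big)b_k .
\end{equation}
\item Locally in $v$ there is a smooth map $u=u(v)\in\U(r)\times K'$ such that $u^{-1}\cdot v(s)$ converges exponentially to $v^\infty$, together with its derivatives in $v$.
\item The metric $[b_0]_0^\dagger[b_0]_0$, with $s=-\log|z|$, is adapted to the flag $F$ of $v$.
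\end{enumerate}
\end{lemma}

\begin{proof}
The factorizations exist for small $s$. We normalize them by requiring $[\dot b_kb_k^{-1}]_0$ to be hermitian. As long as they exist, the loops in (1) lie in $\cW^{\ge0}$ and $\cW^{\ge-1}$. They are interchanged by $*$, because of \eqref{eq:intertwine} and $b_k^*=e^{-2sT_k}b_k^{-1}$. So they form the flat line of a point $v(s)\in Z$, with $T_k(s)=b_kT_kb_k^{-1}$. Differentiating the factorization gives $\dot b_kb_k^{-1}+(\dot b_kb_k^{-1})^*=-2T_k(s)$, which is \eqref{eq:bdot}. On each edge we obtain
\[
\dot x=y^\dagger yx-xyy^\dagger,\qquad\dot y=yxx^\dagger-x^\dagger xy .
\]
This is the downward gradient flow of the quartic $\mathcal D=\frac12\sum_k(|x_ky_k|^2-|y_kx_k|^2)$.

For a square matrix $R$ let $\Delta(R)$ be $|R|^2$ minus the sum of the squared moduli of its eigenvalues. By Schur's triangular form, $\Delta\ge0$ and $\Delta$ is unchanged by adding scalars. The matrices $x_ky_k$ and $y_kx_k$ have the same non-zero eigenvalues, and $R_\ell$ is scalar. Hence on $Z$
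\[
2\mathcal D=\sum_{k\ge1}\big(\Delta(R_{k-1})-\Delta(R_k)\big)=\Delta(R_0)=\Big|R_0-\sum_km_k\pi_k\Big|^2,
\]
where $\pi_k$ is the orthogonal projection onto $F_k\ominus F_{k+1}$. By Euler's identity $\frac{d}{ds}|v(s)|^2=-8\mathcal D\le0$. So $v(s)$ stays bounded, and the linear equation \eqref{eq:bdot} extends the factorizations to the end point of any finite interval on which they exist. By openness they exist for all $s\ge0$. This proves (1).

The function $\mathcal D(v(s))$ is non-increasing and integrable, so it tends to $0$. The assignment $(F,R_0)\mapsto(F,R_0-\sum m_k\pi_k)$ identifies $Z/K'$ with a vector bundle over the flag manifold, and $2\mathcal D$ is the squared fibre norm. Thus the zero set of $\mathcal D|_Z$ is a Morse--Bott minimum, and it is the single orbit $(\U(r)\times K')\cdot v^\infty$. Such a minimum is a normally hyperbolic attracting manifold for the gradient flow. The limit of a trajectory therefore depends smoothly on its initial point, and the convergence is exponential, including derivatives. This proves (2).

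Finally, $\beta=[b_0]_0$ solves $\dot\beta=-S_0(s)\beta$, and $S_0(s)$ converges exponentially to $S_\infty=\sum\alpha_k\pi_k(\infty)$. By Levinson's theorem $\beta=(1+o(1))e^{-sS_\infty}C$ for a constant invertible $C$. The flag of $v(s)$ is $\beta F$, and it converges to the flag $F(\infty)$ of the limit. As the weights increase, $F(\infty)$ is the repelling fixed point of $e^{-sS_\infty}$ on the flag manifold. No other trajectory converges to it, so $CF=F(\infty)$. This gives (3).
\end{proof}

\subsection{Reconstruction of self-duality solutions}

\begin{proposition}\label{pro:solution}
If $\varepsilon$ is small enough, the following holds for all admissible $\tau$ with $|\tau|<\varepsilon$ and all $v\in\cB$ with $\mu(\bv)=\zeta_\tau$. Evaluate $\eta$ and $H$ at $w(\bv(\lambda))$. Then $H=B^*B$ for a smooth map $B\colon\Sigma^0\to\Lambda_+$, and
\[
\cA=\eta.B^{-1}
\]
is the associated family of an adapted harmonic metric on \eqref{eq:higgs}. On the regular part of the level set, after a unitary gauge transformation chosen locally in $v$, the family $\cA$ has the asymptotics required in \textup{(H)} and satisfies $\cO_\Sigma(\cA)=\varpi$.
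\end{proposition}

\begin{proof}
\emph{Step 1: the residues.} By \eqref{eq:real} and Proposition \ref{pro:H},
\[
H^*=H,\qquad c_i^*=c_i,\qquad\eta=(-\eta^*).H,\qquad\by_{i,1}=\bx_{i,1}^*c_i .
\]
The residues $A_i=\bx_{i,1}\by_{i,1}$ and the loops $\by^j$ lie in $\cW^{\ge-1}$, and the $\bx^j$ lie in $\cW^{\ge0}$. By Lemma \ref{lem:potential}(1) we get $\eta\in\cW^{\ge-1}$, and $[\eta]_{-1}=\psi(w(v))$ is the Higgs field.

Factor $c_i=\gamma_i^*\gamma_i$ with $\gamma_i\in\Lambda_+$ close to $1$. In the $i$-th leg of $\bv$, replace the first edge by $(\gamma_i\bx_{i,1},\by_{i,1}\gamma_i^{-1})$. The result lies in $\mathbf V^+$ and satisfies $\by=\bx^*$. So it is the flat line of a point $\tilde v_i$, and $\tilde v_i\in Z$ because the moment map along the leg has not changed. For this point $T_0=\gamma_iA_i\gamma_i^{-1}$, and its flag is $[\gamma_i]_0F_i$. In particular, \eqref{eq:higgs} has flags and residues of the prescribed type. At $p_0$ the leg is empty, $\gamma_0=1$, and $T_0=A_0=\tau_{0,0}$.

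\emph{Step 2: the factorization.} Outside the discs $H$ is uniformly close to $1$, so it factors. On $D_i$ we drop the index $i$. Let $T=T_0$ and $b=b_0$ be given by Lemma \ref{lem:leg} for $\tilde v_i$. Then $|z|^{2T}=b^*b$, and \eqref{eq:Hloc} becomes
\[
H=(Pb\gamma)^*(Pb\gamma),\qquad P=b\gamma\,G^{-1}\gamma^{-1}b^{-1}.
\]
By Lemma \ref{lem:leg}(1) we have $\|T(s)\|\le C\varepsilon$, with $C$ independent of $\tau$. Equation \eqref{eq:bdot} then gives $\|b^{\pm1}\|\le e^{C\varepsilon s}$, after enlarging $C$. By Gronwall's lemma the derivatives of $b^{\pm1}$ in $v$ also grow at most at an exponential rate $O(\varepsilon)$. On the other hand $G-1=O(\varepsilon e^{-s})$, and the derivatives of $G$ in $s$, $\theta$ and $v$ are $O(e^{-s})$. For small $\varepsilon$ we conclude that $P-1=O(\varepsilon e^{-s/2})$ on the whole punctured disc. The first and second derivatives of $P$ are $O(e^{-s/2})$.

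Hence $P^*P=\beta^*\beta$ with $\beta\in\Lambda_+$ satisfying the same estimates, and $H=(\beta b\gamma)^*(\beta b\gamma)$. Thus $H$ factors at every point of $\Sigma^0$. Requiring $[B]_0$ to be positive hermitian gives a global smooth $B$.

\emph{Step 3: the solution.} We have $\cA=\eta.B^{-1}=(-\eta^*).B^*=-\cA^*$. Moreover $\cA\in\cW^{\ge-1}$, and $[\cA]_{-1}$ has type $(1,0)$. So the flat family $d+\cA$ has the form \eqref{eq:family}. The lowest coefficients show that $h=[B]_0^\dagger[B]_0$ is a harmonic metric for \eqref{eq:higgs}. Near a puncture $h$ is mutually bounded with $[b\gamma]_0^\dagger[b\gamma]_0$. By Lemma \ref{lem:leg}(3) and Step 1 it is adapted to $F_i$. Here we may pass to a holomorphic frame of $\dbar+a$, since the change of frame is $1+O(|z|)$ and the weights are small.

Let $u$ now denote the $\U(r)$-component of the map in Lemma \ref{lem:leg}(2). On $D_i$, the loop $B$ differs from $\beta b\gamma$ by a $\lambda$-independent unitary factor, which is close to $1$ on $\partial D_i$. Locally in $v$, this factor and the constant $u$ extend to unitary gauge transformations of $\Sigma^0$. So we may assume that near the puncture $B=u^{-1}\beta b\gamma$, that is,
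\begin{equation}\label{eq:four}
B^{-1}=G\cdot\gamma^{-1}\cdot(b^{-1}u)\cdot U,\qquad U=u^{-1}P\beta^{-1}u=1+O(e^{-s/2}).
\end{equation}
The first two factors transform $\eta$ into $T\,dz/z$. By \eqref{eq:bdot}, the third transforms this into the solution of Nahm's equations
\[
\cN=u^{-1}\Big(\lambda^{-1}R_0(s)\frac{dz}z+iS_0(s)\,d\theta+\lambda R_0(s)^\dagger\frac{d\bar z}{\bar z}\Big)u .
\]
By Lemma \ref{lem:leg}(2), $\cA=\cN.U$ converges exponentially to \eqref{eq:modelsol}, and its variations decay exponentially.

\emph{Step 4: the symplectic form.} Apply Lemma \ref{lem:boundary} to \eqref{eq:four} on the circles $|z|=e^{-s}$ and let $s\to\infty$. The contributions of $G$ and $U$ tend to $0$. Write $\Omega_i$ for the part of $\Omega$ belonging to the $i$-th leg. The factor $\gamma^{-1}$ contributes $\Omega_i(\bv)-\Omega_i(\ul{\tilde\bv}_i)$.

The factor $b^{-1}u$ is constant on the circle. It contributes $\Omega_i(\ul{\tilde\bv}_i)$ minus the form of the leg transformed by $u^{-1}b$ at the central vertex. By the remark after Lemma \ref{lem:boundary}, we may also transform at the other vertices, by the $b_k$ and by the $K'$-component of the map in Lemma \ref{lem:leg}(2). The transformed leg then converges, with derivatives, to the fixed flat line of $v^\infty$. So its form tends to $0$. At $p_0$ these two factors contribute nothing. Using Lemma \ref{lem:potential}(3), we get
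\[
\cO_\Sigma(\cA)=\cO_\Sigma(\eta)+\sum_{i\ge1}\Omega_i(\bv)=\varpi .\qedhere
\]
\end{proof}

\subsection{The isometry}
\begin{proof}[Proof of Theorem \ref{thm:model}]
Part (1) is Proposition \ref{pro:HK} together with \eqref{eq:varpi}. The order of the error term in $\kappa$ is established in Proposition \ref{pro:kappa} below. By Proposition \ref{pro:solution} and (S), formula \eqref{eq:higgs} defines a map $\cB\hq_\tau K\to\cM(\tau)$.

Suppose $v$ and $\hat v$ have the same image. By (S) there is a unitary gauge transformation $u$ with $\hat\cA=\cA.u$. Then $Y=B^{-1}u\hat B$ takes values in $\Lambda_+$ and satisfies
\[
\hat\eta=\eta.Y,\qquad\hat H=Y^*HY .
\]
At $p_0$ both potentials have the same scalar normal form. Hence $Y_0=G_0^{-1}Y\hat G_0$ is independent of $z$. It equals $\lim_{z\to p_0}Y$, so it lies in $\Lambda_+$. From \eqref{eq:Hloc} and $c_0=1$ we get $Y_0^*Y_0=1$. Thus $Y_0$ is a constant unitary matrix.

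After acting on $\hat v$ by $Y_0$ we may assume $Y_0=1$. Then the monodromies $M$ of the two potentials agree for all $|\lambda|=1$. Since $M$ is injective, $w(\bv)=w(\hat\bv)$, and then $Y=1$. So the loop components, the $\gamma_i$, the residues and the harmonic metrics agree. The harmonic metric determines the flags. By the description of $Z/K'$, the legs of $v$ and $\hat v$ differ by elements of the groups $K'$. This proves injectivity.

For $\hat v=v$ the same argument shows that every unitary automorphism of the solution comes from an element of the stabilizer of $v$, with $\U(r)$-component $Y_0$. Conversely, by equivariance, each element of the stabilizer acts as an automorphism through its $\U(r)$-component. The groups $K'$ act freely, so an element of the stabilizer is scalar if this component is. By (S), $v$ is regular if and only if its image is stable.

The regular locus of $\cB\hq_\tau K$ is a hyper-K\"ahler manifold \cite{HKLR}. By Proposition \ref{pro:solution} and (H), our map pulls $\varpi_\cM$ back to its twisted symplectic form. So the map is an immersion, and it is open because both sides have dimension \eqref{eq:dim}. The three K\"ahler forms determine the metric and the complex structures, so the map is a hyper-K\"ahler isometry.
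\end{proof}

\section{The rescaled metric}\label{sec:limit}

\subsection{First order approximation}
For $v\in V$ consider the matrix-valued measure of total mass zero
\[
\rho=\sum_{i=0}^nA_i\delta_{p_i}+\frac i{2\pi}\sum_{j,k}[x^j,y^k]\,\nu_k\wedge\bar\nu_j .
\]
Let $f$ solve $\dbar\partial f=2\pi i\rho$. Near $p_i$ we have $f=A_i\log|z|^2+f_i+o(1)$, and we normalize $f_0=0$. The \emph{Green energy} of $\rho$ is the complex quartic polynomial
\[
Q(v)=\frac12\sum_i\tr(A_if_i)+\frac i{4\pi}\sum_{j,k}\int_\Sigma\tr\big(f\,[x^j,y^k]\big)\,\nu_k\wedge\bar\nu_j .
\]
Define $Q_x$ and $Q_y$ by $\delta Q=\tr(Q_x\delta x+Q_y\delta y)$.

\begin{lemma}\label{lem:cubic}
We have $L\sigma(v)=v+(Q_y,-Q_x)+O(|v|^4)$.
\end{lemma}

\begin{proof}
We expand in homogeneous terms in $v$, so the $A_i$ have degree $2$. Put $\chi=a+\varphi$ and write $-\chi'^\dagger=\chi+e_2+e_3+\cdots$ with harmonic forms $e_k$. This is the harmonic form attached to the loop components of $L\sigma(v)$. The quadratic part of $\eta$ is $\partial f$, and that of $\eta'^\dagger$ is $\dbar f-e_2$.

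Expand $H=1+H_1+H_2+\cdots$. Equation \eqref{eq:dH} gives $dH_1=0$ and $dH_2=df-e_2$. An exact harmonic form vanishes, so $e_2=0$. The normalization $c_0=1$ gives $H_1=0$ and $H_2=f$. In particular $c_i=1+f_i+O(|v|^3)$. In degree three,
\[
dH_3=[f,\chi]-e_3+(\text{forms orthogonal to all harmonic forms}).
\]
Since $H_3$ grows at most logarithmically, $dH_3$ is orthogonal to all harmonic forms. So $e_3$ is the harmonic projection of $[f,\chi]$. By \eqref{eq:sigma}, the cubic part of $L\sigma$ is therefore $(f_ix_{i,1},-y_{i,1}f_i)$ on the first edges, zero on the other edges of the legs, and
\[
\Big(\frac i{2\pi}\sum_l\int[f,x^l]\,\nu_j\wedge\bar\nu_l,\ \ \frac i{2\pi}\sum_l\int[f,y^l]\,\nu_l\wedge\bar\nu_j\Big)
\]
on the $j$-th loop. By Green's formula the pairing defining $Q$ is symmetric, so
\[
\delta Q=\sum_i\tr(f_i\,\delta A_i)+\frac i{2\pi}\sum_{j,k}\int\tr\big(f\,\delta[x^j,y^k]\big)\nu_k\wedge\bar\nu_j .
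\]
Comparing the two expressions proves the lemma.
\end{proof}

\begin{proposition}\label{pro:kappa}
We have $\kappa=|v|^2+\kappa_4+O(|v|^5)$, where
\begin{equation}\label{eq:kappa4}
\kappa_4(v)=\big[Q(\ul\bv)\big]_0 .
\end{equation}
\end{proposition}

\begin{proof}
The constant term of $\varpi=i\tr(\delta\bx\wedge\delta\by)$ is
\[
2\omega=-i\,\delta\vartheta,\qquad\vartheta=\tr\big([\by]_0\,\delta x-[\bx]_1\,\delta y\big).
\]
By Lemma \ref{lem:cubic}, equation \eqref{eq:real} reads $\by^*=\bx+Q_y(\ul\bv)$ and $\bx^*=\by-Q_x(\ul\bv)$ up to $O(|v|^4)$. To the same order, therefore,
\[
[\bx]_1=-y^\dagger-[Q_y(\ul\bv)]_1,\qquad[\by]_0=x^\dagger+[Q_x(\ul\bv)]_0 .
\]
The $\partial$-operator of $V$ satisfies $\partial\ul\bx=\delta x$ and $\partial\ul\by=\lambda^{-1}\delta y$. Hence $\vartheta=\partial\big(|v|^2+[Q(\ul\bv)]_0\big)+O(|v|^4)$. Finally, $Q$ is quadratic in $x$ and in $y$. So the terms of $Q(\ul\bv)$ that are holomorphic or anti-holomorphic in $v$ carry a factor $\lambda^{\mp2}$, and $[Q(\ul\bv)]_0$ has no pluriharmonic part.
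\end{proof}

\subsection{The limit $t\to0$}
\begin{proof}[Proof of Theorem \ref{thm:limit} and Theorem \ref{thm:taylor}(1)]
Put $\kappa^t(v)=t^{-1}\kappa(\sqrt t\,v)$ and $\mu^t_{\mathbb R}(v)=t^{-1}\mu_{\mathbb R}(\sqrt t\,v)$. On bounded sets these are real analytic in $(\sqrt t,v)$ up to and including $t=0$. They differ from the flat potential and moment map by $O(t)$.

Let $v$ be a point of the flat level set over $\overline{\mathcal U}$. We look for a hermitian $\xi$ in the Lie algebra of $K^\C$, orthogonal to the scalars, such that
\begin{equation}\label{eq:xi}
\mu^t_{\mathbb R}(e^\xi\cdot v)=[\zeta_\tau]_0 .
\end{equation}
Both sides have total trace zero. At $t=0$ the equation holds for $\xi=0$, and its linearization is the positive definite form $2|\xi\cdot v|^2$, because $v$ is regular. The implicit function theorem gives a $K$-equivariant solution $\xi=O(t)$, real analytic in $(\sqrt t,v)$. The complex moment map equation is preserved by $K^\C$. So $\sqrt t\,e^\xi\cdot v$ defines a regular point of $\cB\hq_{t\tau}K$, and we let $\iota_t[v]$ be its image in $\cM(t\tau)$.

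By equivariance, $\iota_t[v]$ is the Higgs bundle \eqref{eq:higgs} attached to $\sqrt t\,v$ and $t\tau$. Hence $\iota_t$ is holomorphic. For $g=0$ it is the trivial bundle with Higgs field $t\sum(x_{i,1}y_{i,1}+m_{i,0})\frac{dz}{z-p_i}$, as in \cite{GM,Yae}. The map $\iota_t$ is injective by Theorem \ref{thm:model}, since a $K^\C$-orbit meets the flat level set in at most one $K$-orbit.

By Theorem \ref{thm:model}, the form $t^{-1}\iota_t^*\omega_\cM$ lifts to the pull-back of $\frac i2\partial\dbar\kappa^t$ under $v\mapsto e^\xi\cdot v$. It is therefore analytic in $\sqrt t$ and equal to $\omega_\cX+O(t)$. In particular $\iota_t$ is an open embedding. For $g=0$ the tuple $w(v)$ is even in $v$. Then $\sigma$ and $\bv$ are odd and $\kappa$ is even, so everything is analytic in $t$. This proves Theorem \ref{thm:limit}.

A local potential of the reduced K\"ahler form is given by the critical value of $\kappa^t(k\cdot v)-\sum[\zeta_\tau]_0\log|\det k|^2$ as a function of $k\in K^\C$. Here the sum is over the vertices and $v$ runs through a local holomorphic slice, see \cite[Section 3(E)]{HKLR}. Since $\kappa^t=|v|^2+t\kappa_4+O(t^{3/2})$, the first variation of this critical value is $\kappa_4$ evaluated on the flat level set. This is the expansion in Theorem \ref{thm:taylor}(1).

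For $g=0$ take $p_0=\infty$, $z_0=1/z$ and $z_i=z-p_i$. Then $f=\sum A_j\log|z-p_j|^2$ and $Q=\sum_{i<j}\log|p_i-p_j|^2\tr(A_iA_j)$. Inserting $A_i=\ul\bx_{i,1}\ul\by_{i,1}=\lambda^{-1}R_i+S_i-\lambda R_i^\dagger$ gives \eqref{eq:sphere}.
\end{proof}

\begin{example}
In the setting and notation of \cite{HHT}, the punctures are $\pm p^{\pm1}$ and the residues are determined by three loops with $x_1^2+x_2^2+x_3^2=1$. Up to an additive constant, \eqref{eq:sphere} becomes
\[
\kappa_4=16\,[x_2^2]_0\log\Big|\frac{p^2-1}{2p}\Big|+16\,[x_3^2]_0\log\Big|\frac{p^2+1}{2p}\Big| .
\]
For $p=e^{i\pi/4}$ and in their coordinates $(u,v)$ this is, again up to a constant,
\[
8\log2\,\Big(\frac{(|u|^2-|v|^2)^2}{(|u|^2+|v|^2)^2}+|u|^4+|v|^4-4|u|^2|v|^2\Big).
\]
Their energy is $2\pi$ times the derivative $c\,\partial_c$ of the potential along $\Psi\mapsto c\Psi$. Its first variation is therefore $16\pi\log2\,(|u|^4+|v|^4-4|u|^2|v|^2)$, in agreement with the value computed there.
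\end{example}

\section{Higher order derivatives}\label{sec:higher}

Let $g=0$, with $p_0=\infty$ and the coordinates chosen above. Consider functions on $\Sigma^0$ which near each $p_i$ are polynomials in $\log|z_i|$ with real analytic coefficients. The \emph{regularized value} of such a function at $p_i$ is the value there of the coefficient of $(\log|z_i|)^0$. For words in the letters $1,\dots,n$ define functions of this kind by
\[
\mathcal L_\emptyset=1,\qquad\partial\mathcal L_{i_1\dots i_k}=\mathcal L_{i_1\dots i_{k-1}}\frac{dz}{z-p_{i_k}},
\]
with regularized value $0$ at $\infty$ for $k\ge1$. For example, $\mathcal L_i=\log|z-p_i|^2$.

These functions are unique, because an anti-holomorphic function on $\Sigma^0$ of logarithmic growth is constant. They exist, because they occur as matrix entries of $H$ when the $A_i$ are suitable strictly upper triangular matrices. They are Brown's single-valued hyperlogarithms \cite{Br}, based at $\infty$. We call the regularized values $\mathcal L_{i_1\dots i_k}(p_j)$ \emph{single-valued multiple polylogarithms} of weight $k$. They define the spaces $\mathcal H_k$ of Theorem \ref{thm:taylor}, with $\mathcal H_0=\Q(i)$. By definition $\mathcal H_k\mathcal H_l\subset\mathcal H_{k+l}$ and $\overline{\mathcal H_k}=\mathcal H_k$.

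\begin{proof}[Proof of Theorem \ref{thm:taylor}(2)]
In genus zero $\eta'^\dagger$ has type $(0,1)$, so \eqref{eq:dH} gives $\partial H=H\eta$. By \eqref{eq:Hloc}, the homogeneous terms of $H$ have the required form near the punctures, and the regularized value of $H$ at $p_j$ is $c_j$. Induction on the degree and uniqueness give
\[
H=\sum\mathcal L_{i_1\dots i_k}A_{i_1}\cdots A_{i_k},\qquad c_j=\sum\mathcal L_{i_1\dots i_k}(p_j)\,A_{i_1}\cdots A_{i_k}.
\]
The real section satisfies $\by=\bx^*$ on all but the first edges of the legs, where
\begin{equation}\label{eq:recursion}
\by_{j,1}-\bx_{j,1}^*=\bx_{j,1}^*\sum_{k\ge1}\ \sum_{i_1,\dots,i_k}\mathcal L_{i_1\dots i_k}(p_j)\,(\bx_{i_1,1}\by_{i_1,1})\cdots(\bx_{i_k,1}\by_{i_k,1}).
\end{equation}
The part of degree $2k+1$ in $v$ of the right hand side involves only terms of $\bv$ of lower degree. Inverting \eqref{eq:linear} requires only sums, signs and conjugation of coefficients. So \eqref{eq:recursion} is a recursion for $\bv$. It shows by induction that the part of $\bv$ of degree $2k+1$ is a polynomial in $v,\bar v,\lambda^{\pm1}$ with coefficients in $\mathcal H_k$.

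It follows from \eqref{eq:varpi} that the coefficients of $t^k$ in $\kappa^t$ and $\mu^t_{\mathbb R}$ are polynomials over $\mathcal H_k$. The linearization of \eqref{eq:xi} at $t=0$ does not depend on the punctures. By induction, the coefficient of $t^k$ in $\xi$ is a finite $\mathcal H_k$-linear combination of functions independent of the punctures. The same then holds for the pull-back of $\frac i2\partial\dbar\kappa^t$ under $v\mapsto e^\xi\cdot v$. Since the complex structure of $\cX(\tau)$ is fixed, it holds for the metric.
\end{proof}

\begin{thebibliography}{HKLR}

\bibitem[AM]{AM} A.~Alekseev, A.~Malkin, \emph{Symplectic structure of the moduli space of flat connection on a Riemann surface}, Comm. Math. Phys. 169 (1995).

\bibitem[BBM]{BBM} K.~Baune, J.~Broedel, Y.~Moeckli, \emph{Single-valued polylogarithms for higher genera}, arXiv:2606.17911.

\bibitem[Bi]{Bi} R.~Bielawski, \emph{Nahm's, Basu-Harvey-Terashima's equations and Lie superalgebras}, arXiv:1503.03779.

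\bibitem[BB]{BB} O.~Biquard, P.~Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).

\bibitem[Br]{Br} F.~Brown, \emph{Polylogarithmes multiples uniformes en une variable}, C. R. Math. Acad. Sci. Paris 338 (2004); and \emph{Single-valued hyperlogarithms and unipotent differential equations}, preprint (2004).

\bibitem[Cao]{Cao} S.~Cao, \emph{Asymptotics of Hitchin metrics and modularity of exceptional ALG gravitational instantons}, arXiv:2611.25655.

\bibitem[DHS]{DHS} E.~D'Hoker, M.~Hidding, O.~Schlotterer, \emph{Constructing polylogarithms on higher-genus Riemann surfaces}, arXiv:2306.08644.

\bibitem[DPW]{DPW} J.~Dorfmeister, F.~Pedit, H.~Wu, \emph{Weierstrass type representation of harmonic maps into symmetric spaces}, Comm. Anal. Geom. 6 (1998).

\bibitem[FY]{FY} L.~Fredrickson, A.~Yae, \emph{Hyperk\"ahler degenerations from parabolic $\mathrm{SL}(2,\C)$-Higgs bundles moduli spaces on the punctured sphere to hyperpolygon spaces}, arXiv:2601.10656.

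\bibitem[GM]{GM} L.~Godinho, A.~Mandini, \emph{Hyperpolygon spaces and moduli spaces of parabolic Higgs bundles}, Adv. Math. 244 (2013).

\bibitem[GW]{GW} S.~Gukov, E.~Witten, \emph{Gauge theory, ramification, and the geometric Langlands program}, arXiv:hep-th/0612073.

\bibitem[HHM]{HHM} L.~Heller, S.~Heller, C.~Meneses, \emph{Semiclassical limits of strongly parabolic Higgs bundles and hyperpolygon spaces}, arXiv:2512.24236.

\bibitem[HHT]{HHT} L.~Heller, S.~Heller, M.~Traizet, \emph{Loop group methods for the non-abelian Hodge correspondence on a 4-punctured sphere}, arXiv:2205.12106.

\bibitem[Hi]{Hi} N.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[HKLR]{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om, M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).

\bibitem[Ki]{Ki} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

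\bibitem[Ko]{Ko} H.~Konno, \emph{Construction of the moduli space of stable parabolic Higgs bundles on a Riemann surface}, J. Math. Soc. Japan 45 (1993).

\bibitem[Kr1]{Kr1} P.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).

\bibitem[Kr2]{Kr2} P.~Kronheimer, \emph{A hyper-K\"ahlerian structure on coadjoint orbits of a semisimple complex group}, J. London Math. Soc. 42 (1990).

\bibitem[Na]{Na} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac-Moody algebras}, Duke Math. J. 76 (1994).

\bibitem[RS]{RS} S.~Rayan, L.~Schaposnik, \emph{Moduli spaces of generalized hyperpolygons}, Quart. J. Math. 72 (2021).

\bibitem[Si]{Si} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Yae]{Yae} A.~Yae, \emph{Star-shaped Nakajima quiver varieties, parabolic Higgs bundle moduli spaces, and their holomorphic symplectic structures}, arXiv:2606.23369.

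\end{thebibliography}

\end{document}
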